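\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremA}{Theorem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\bM}{\mathbb M}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\rk}{\operatorname{rk}}
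\newcommand{\eps}{\epsilon}

\title[A criterion for semistable resolution of local models]
{From Grassmannians of bimodules to a criterion for semistable
resolution of local models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which local models of Shimura varieties, for split classical
groups and arbitrary parahoric level, have an equivariant semistable
resolution. In every rank and residue characteristic, such a resolution exists
exactly when the parahoric subgroup lies in a hyperspecial one. It is then an
explicit blow-up, whose charts come from Grassmannians of sub-bimodules. In all
other cases, every equivariant regular model with strict normal crossings has a
component of even multiplicity. As an application we obtain semistable
resolutions of the cyclic matrix equations for any number and size of matrices,
without base change.
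\end{abstract}

\maketitle

\section{Introduction}
Local models are projective schemes over a discrete valuation ring which have
the same singularities as integral models of Shimura varieties with parahoric
level. They go back to \cite{dJ93,RZ96} and were defined group-theoretically in
\cite{PZ13}; see \cite{PRS13} for a survey. A local model $\bM$ carries an
action of a parahoric group scheme $\cG$, and equivariant modifications of $\bM$
induce modifications of the Shimura variety. He, Pappas and Rapoport
\cite{HPR20} classified the semistable local models, and their list is short.
For the others one asks for an \emph{equivariant semistable resolution}: a proper
$\cG$-equivariant morphism $Y\to\bM$ which is an isomorphism on generic fibres,
with $Y$ regular and its special fibre a reduced divisor with strict normal
crossings.

The known resolutions require a small rank or a short lattice chain. De Jong
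\cite{dJ93} and Genestier \cite{Ge00} treated symplectic groups of genus $2$ and
$3$, and G\"ortz \cite{Go04} treated $\GL_4$ and $\GL_5$. Faltings resolved the
case of two lattices \cite{Fa97} and found toroidal resolutions for some longer
chains \cite{Fa01}. The general existence question is discussed in
\cite{Gora19}. Pappas conjectured that regular models with normal crossings,
possibly non-reduced, always exist \cite{Pa18}. Such models, and in some cases
semistable ones, were constructed at and near maximal parahoric level in
\cite{PZa22,YZZa,YZZb,YZZc}.

The aim of this paper is to decide the existence question for all split
classical groups and all parahoric subgroups. Let $\cO$ be a complete discrete
valuation ring with uniformizer $\pi$, fraction field $K$ and perfect residue
field $\kappa$. Let $G$ be a split adjoint group over $K$ with simple factors of
types $A$, $B$, $C$, $D$. Let $\mu$ be a minuscule cocharacter which is
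non-trivial on every simple factor (the other factors play no role). We fix a
facet $\mathbf f$ of the building, with parahoric group scheme $\cG$. The generic
fibre of the local model $\bM$ is the flag variety $X_K$ attached to $\mu$.

\begin{theoremA}\label{thm:A}
The local model $\bM$ has an equivariant semistable resolution if and only if
$\cG(\cO)$ is contained in a hyperspecial subgroup, that is, if and only if the
closure of $\mathbf f$ contains a special vertex.
\end{theoremA}

The condition always holds in type $A$. In type $C$ it says that the lattice
chain contains a lattice which is self-dual up to a scalar. Groups which split
over an unramified extension are covered after passing to that extension.

Suppose that the condition holds. After a central modification we have
$G\subset\GL(V)$, the flag variety parametrizes certain subspaces $F\subset V$,
and $\cG$ is the stabilizer modulo $\pi$ of a flag $(V_i)$. From the Fitting
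ideals of the sheaves
\[
\cT_i=V/(F+V_i+\pi V)
\]
we build an ideal $\fb$. Blowing it up makes the elementary divisors of all the
$\cT_i$ defined and totally ordered by divisibility.

\begin{theoremA}\label{thm:B}
If the closure of $\mathbf f$ contains a special vertex, then the blow-up of
$\bM$ along $\fb$ is an equivariant semistable resolution.
\end{theoremA}

The proof rests on an idea of Feigin and Reineke \cite{FR25}. They compactify a
space of linear maps by attaching a subspace to each pair of vertices of a
quiver. The whole collection is a sub-bimodule of a projective bimodule, and
projectivity is used to show that the resulting Grassmannian is unobstructed. We
attach a subspace to each pair consisting of a step of the flag and a step of a
factorization $\pi=t_1\cdots t_m$. The bimodule is again projective, and it
provides smooth charts for the blow-up.

Several other ingredients have precedents. The scheme $\widetilde Z$ of section
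\ref{sec:bimodules} is a case of the interpolation of Drinfeld and Gaitsgory
\cite{DG14}. Chains of points of $\widetilde Z$ are broken $\bG_m$-orbits, as in
Thaddeus' treatment of complete collineations \cite{Th99}. Diagonalization by
blowing up Fitting ideals appears in \cite{HL11}, and elementary divisors
relative to a flag were used in \cite{DN17} to study arcs on Grassmannians.

The converse holds in a stronger form, in which the model is not required to
map to $\bM$.

\begin{theoremA}\label{thm:C}
Suppose that the closure of $\mathbf f$ contains no special vertex. Let $Y$ be a
proper, flat, regular $\cG$-equivariant model of $X_K$ whose reduced special
fibre has strict normal crossings. Then the special fibre has a component of
even multiplicity.
\end{theoremA}

Theorems \ref{thm:B} and \ref{thm:C} together give Theorem \ref{thm:A}. In
particular, at a non-special vertex of a split group, regular models such as
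those of \cite{PZa22,YZZc} cannot be improved equivariantly to semistable ones.
The proof of Theorem \ref{thm:C} is a fixed point argument in the spirit of
Koll\'ar and Szab\'o \cite[Appendix]{RY00}. We do not treat ramified groups or
the types $E_6$ and $E_7$.

Section \ref{sec:models} describes the local models and the ideal $\fb$.
Section \ref{sec:bimodules} introduces the Grassmannians of sub-bimodules, and
section \ref{sec:examples} contains examples, among them the cyclic matrix
equations. Smoothness of the charts is proved in section \ref{sec:smooth} and
Theorem \ref{thm:B} in section \ref{sec:resolution}. Section
\ref{sec:nonspecial} deals with the remaining facets and proves Theorem
\ref{thm:C}.

\section{Local models and elementary divisors}\label{sec:models}
Schemes are separated and of finite type over $\cO$, and \emph{flat} means flat
over $\cO$. A flat scheme is \emph{semistable} if it is regular, its generic
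fibre is smooth, and its special fibre is a reduced divisor with strict normal
crossings. This is a Zariski local property. The basic example is
\[
\Sigma_m=\operatorname{Spec}\cO[t_1,\dots,t_m]/(t_1\cdots t_m-\pi).
\]
We use the following elementary fact.
\begin{itemize}
\item[$(*)$] If $Y_1\to Y_2$ is smooth and $Y_2$ is semistable, then so is $Y_1$.
The converse holds if the morphism is surjective with geometrically connected
fibres, since the components of the two special fibres then correspond
bijectively.
\end{itemize}

\subsection{The local model}
Until section \ref{sec:nonspecial} we assume that the closure of $\mathbf f$
contains a special vertex. This vertex gives a split reductive model of $G$ over
$\cO$, and $\cG$ is the dilatation of $G$ along $Q_\kappa$ for a parabolic
subgroup $Q$. We choose a split maximal torus of $Q$ and conjugate $\mu$ into it.

There is a split reductive group $G'$ with adjoint group $G$ and a closed
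embedding $G'\subset\GL(V)$ such that $\mu$ lifts to a cocharacter with weights
$0$ and $1$ on $V$. For simple $G$ we take:
\begin{itemize}
\item $\GL_n$ or $\mathrm{GSp}_{2g}$ with the standard representation, in types
$A$ and $C$;
\item $\mathrm{GO}^\circ_{2g}$ with the standard representation, for the two
spinor coweights in type $D$;
\item $\mathrm{GSpin}$ acting on the even Clifford algebra by left
multiplication, when $X_K$ is a quadric.
\end{itemize}
In general we take products. The parahoric group scheme of $G'$ is
$G'\times_G\cG$, which is faithfully flat over $\cG$. So invariance of an ideal
can be checked for $G'$, and from now on we write $G$ for $G'$.

Let $V=V^0\oplus V^1$ be the weight decomposition, with $n=\rk V$ and
$r=\rk V^0$, so that $0<r<n$. Let $X$ be the $G$-orbit of $V^0$ in the
Grassmannian, with tautological bundle $F\subset V_X$. A cocharacter defining $Q$
gives a flag
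\[
0=V_0\subset V_1\subset\dots\subset V_h\subsetneq V,\qquad d_i=\rk V_i,
\]
whose scheme-theoretic stabilizer in $G$ is $Q$. Thus $Z=G/Q$ is a closed
subscheme of the variety $\Fl$ of flags of this type in $V$.

By definition \cite{PZ13}, $\bM$ is the closure of $X_K$ in the affine
Grassmannian, at $u=\pi$, of a group scheme over $\cO[u]$. In our situation this
group scheme is the dilatation of $G\times\bA^1$ along $Q\times\{0\}$. Its
torsors are $G$-torsors with a reduction to $Q$ at $u=0$ (see \cite{MRR20}). As
in \cite{Ga01}, the scheme $\bM$ therefore lies in a $Z$-bundle over the
minuscule orbit $X$, and this bundle depends only on the adjoint data. A point
$F\in X$ corresponds to the lattice $F[u]+(u-\pi)V[u]$, whose fibre at $u=0$ is
the vector bundle $\cN=F+\pi V_X$. This gives the description that we use:
\begin{quote}
$\bM$ is the closure of $X_K$ in the bundle of flags of type $(d_i)$ in $\cN$,
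where $X_K$ is embedded by the flag $V_\bullet$ in $\cN[1/\pi]=V_X[1/\pi]$.
\end{quote}
One may also normalize this closure. Semistable schemes are normal, so this
changes none of our statements.

\subsection{Ordered families}
Let $\cT_0,\dots,\cT_h$ be coherent sheaves on a flat scheme $S$, each killed by
$\pi$ and generated by $n$ sections. We call the family \emph{ordered} if,
Zariski locally, $\cT_i\simeq\bigoplus_a\cO_S/(c_{ia})$ with all the $c_{ia}$
totally ordered by divisibility. The $c_{ia}$ divide $\pi$, so they are not zero
divisors. Let $\ff_{i,a}$ be the $a$-th Fitting ideal of $\cT_i$, and put
\begin{equation}\label{eq:ideal}
\fb=\prod_{0\le i,i'\le h}\ \prod_{1\le a,a'\le n}
\bigl(\ff_{i,a-1}\,\ff_{i',a'}+\ff_{i,a}\,\ff_{i',a'-1}\bigr).
\end{equation}
This ideal contains a power of $\pi$, and its formation is compatible with
pull-back.

\begin{lem}\label{lem:ordered}
The family is ordered if and only if $\fb$ is invertible.
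\end{lem}
\begin{proof}
We may work over a local ring. A product of ideals is invertible exactly when
all its factors are. The factors with $(i,a)=(i',a')$ are invertible exactly
when all the $\ff_{i,a}$ are.

Assume that the $\ff_{i,a}$ are invertible. The entries of a presentation matrix
of $\cT_i$ with $n$ rows generate an invertible ideal, so one entry $c$ generates
it. Row and column operations bring the matrix to the form $c\,(1\oplus\Phi)$,
and the ideals of minors of $\Phi$ are again invertible. By induction
$\cT_i\simeq\bigoplus_{a=1}^n\cO_S/(c_{ia})$ with $c_{i,a+1}\mid c_{ia}$.

Conversely, such a decomposition gives $\ff_{i,a}=(c_{i,a+1}\cdots c_{in})$,
which is invertible. The general factor in \eqref{eq:ideal} then equals
$\ff_{i,a}\ff_{i',a'}\cdot(c_{ia},c_{i'a'})$. It is invertible exactly when one
of $c_{ia}$, $c_{i'a'}$ divides the other.
\end{proof}

So the blow-up of $S$ along $\fb$ is flat and has the same generic fibre as $S$.
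A morphism from a flat scheme to $S$ lifts to the blow-up, uniquely, if and only
if the pulled back family is ordered.

Two surjections from a finite free module over a local ring onto the same module
differ by an automorphism. This has the following consequence.
\begin{itemize}
\item[$(**)$] If $E$ is a vector bundle of rank $q$ and
$E/L\simeq\bigoplus_{j=1}^q\cO_S/(c_j)$, then locally $E$ has a basis $(f_j)$
with $L=\bigoplus_j\cO_S\,c_jf_j$.
\end{itemize}

We now take $\cT_i=V_X/(F+V_i+\pi V_X)$ on $X$, and let $Y$ be the blow-up of $X$
along $\fb$.

\begin{lem}\label{lem:map}
The action of $\cG$ lifts to $Y$, and $Y\to X$ factors through an equivariant
morphism $Y\to\bM$. If $Y\to X$ factors through an $X$-scheme $\bM'$ with
$\bM'_K=X_K$, for instance through $\bM$, then $Y$ is the blow-up of $\bM'$ along
$\fb\cO_{\bM'}$.
\end{lem}
\begin{proof}
The group $\cG$ preserves $V_i$ modulo $\pi$. So the $\cT_i$ are equivariant
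sheaves, $\fb$ is invariant, and the action lifts.

By $(**)$, the image of $\cN_Y$ in $(V/V_i)_Y$ is locally free of rank $n-d_i$.
The kernels form a flag of subbundles of $\cN_Y$ which extends $V_\bullet$. Since
$Y$ is flat, this flag defines a morphism to $\bM$, and equivariance can be
checked on the generic fibre.

The ideal $\ff_{0,0}=(\pi^{n-r})$ is a factor of $\fb$, so the blow-up of $\bM'$
is flat. The universal properties give morphisms in both directions between it
and $Y$. They are mutually inverse on generic fibres, hence everywhere.
\end{proof}

\section{Grassmannians of sub-bimodules}\label{sec:bimodules}
Fix $m\ge1$. Put $R=\cO[t_1,\dots,t_m]$ and $s_k=t_1\cdots t_k$, with $s_0=1$.
Let $\Gamma$ be the $R$-algebra of the quiver
\[
0\rightleftarrows1\rightleftarrows\dots\rightleftarrows m,\qquad
x_k\colon k\to k-1,\quad y_k\colon k-1\to k,
\]
with the relations $x_ky_k=t_k$ and $y_kx_k=t_k$. For $0\le l\le m$ we define a
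$\Gamma$-module $J_l$ by
\[
(J_l)_k=s_{\min(k,l)}R,
\]
where $x_k$ acts by inclusion and $y_k$ by multiplication by $t_k$. In the
natural bases, the arrows pointing towards $l$ act by $1$, and each of the others
acts by its $t_k$.

\begin{lem}\label{lem:J}
The modules $J_0$ and $J_m$ are projective. Let $E$ be a module over $\Gamma$ on
an $R$-scheme $S$, with all $E_k$ vector bundles. If the fibre of $E$ at a point
is isomorphic to that of $\bigoplus_jJ_{l_j}$, then $E\simeq\bigoplus_jJ_{l_j}$
near this point.
\end{lem}
\begin{proof}
The relations show that $\Hom_\Gamma(J_0,E)=E_m$ and $\Hom_\Gamma(J_m,E)=E_0$,
which gives the first claim. They also show that $\Hom_\Gamma(E,J_l)=E_l^*$: a
linear form on $E_l$ extends to $E_k$ by composing it with the straight path from
$k$ to $l$. So an isomorphism of fibres lifts to a homomorphism, which is an
isomorphism nearby.
\end{proof}

Let $A$ be the path algebra of $0\to1\to\dots\to h$. Since
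$\Gamma\simeq\Gamma^{\rm op}$, modules over $A\otimes\Gamma$ are
$A$-$\Gamma$-bimodules. We put
\[
N=(V^0\otimes J_0)\oplus(V^1\otimes J_m),\qquad M=Ae_0\otimes N,
\]
where $e_0$ is the idempotent of the vertex $0$. The bimodule $M$ is projective,
and
\[
M_{i,k}=N_k=V^0_R\oplus s_kV^1_R .
\]
Let $\Gr(M)\to\bA^m$ be the Grassmannian of sub-bimodules $W\subset M$ in which
$W_{i,k}$ is a subbundle of rank $d_i$. We write $E=M/W$. Its rows
$E_i=(E_{i,k})_k$ are $\Gamma$-modules.

We identify $N_k$ with $V_R$ by means of $\mu(s_k)$. Then
\begin{equation}\label{eq:xy}
x_k=\mu(t_k)=\mathrm{id}_{V^0}\oplus t_k\,\mathrm{id}_{V^1},\qquad
y_k=t_k\,\mathrm{id}_{V^0}\oplus\mathrm{id}_{V^1}.
\end{equation}
The $k$-th column of $W$ becomes a point $z_k\in\Fl$, and $\Gr(M)$ is closed in
$\Fl^{m+1}\times\bA^m$. We call a point \emph{exact} if
$\rk x_k+\rk y_k\ge n-d_i$ on $E_i$ for all $i$ and $k$. This is an open
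condition.

It remains to impose the group $G$. For $m=1$, let $\widetilde Z$ be the
schematic closure, inside the exact locus of $\Gr(M)$, of the graph
\[
\{(\mu(t)z,\,z,\,t):\ z\in Z,\ t\in\bG_m\}.
\]
For general $m$, let $U\subset\Gr(M)$ be the locally closed subscheme on which
$(z_{k-1},z_k,t_k)\in\widetilde Z$ for all $k$. Thus
\[
U=\widetilde Z\times_Z\widetilde Z\times_Z\dots\times_Z\widetilde Z
\qquad(m\text{ factors}).
\]
A \emph{type} is a collection $\ell=(\ell_{ij})$ of integers in $[0,m]$, for
$0\le i\le h$ and $1\le j\le n-d_i$. Let $U_\ell\subset U\times_{\bA^m}\Sigma_m$
be the locus where $E_i$ is locally isomorphic to $\bigoplus_jJ_{\ell_{ij}}$ for
all $i$. It is open by Lemma \ref{lem:J}.

For a point $z=(W_i)$ of $Z$ we put $\cT'_i=V/(V^0+W_i+\pi V)$. This defines
coherent sheaves on $Z$. The next statement says that sub-bimodules record their
elementary divisors.

\begin{prop}\label{prop:points}
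Let $S$ be a flat scheme with a morphism to $\Sigma_m$, and let $z\in Z(S)$.
There is at most one $S$-point of $U_\ell$ over $\Sigma_m$ with $z_0=z$. It exists
if and only if, locally on $S$,
\begin{equation}\label{eq:type}
z^*\cT'_i\simeq\bigoplus_j\cO_S/(s_{\ell_{ij}})\qquad\text{for all }i.
\end{equation}
\end{prop}
\begin{proof}
The $s_k$ divide $\pi$, so they are not zero divisors, and $N_k$ pulls back to
the subsheaf $V^0_S+s_kV_S$ of $V_S$. Write $z=(W_i)$.

Suppose that the point exists. The $x_k$ become invertible on $S[1/\pi]$, and
$E_{i,k}$ has no $\pi$-torsion. Hence $W_{i,k}=N_k\cap W_i[1/\pi]$, which proves
uniqueness. The sheaf $z^*\cT'_i$ is the cokernel of
$x_1\cdots x_m\colon E_{i,m}\to E_{i,0}$. For $J_l$ this cokernel is
$\cO_S/(s_l)$, so \eqref{eq:type} holds.

Conversely, assume \eqref{eq:type}. By $(**)$, locally $V_S/W_i$ has a basis
$(f_j)$ in which the image of $V^0_S+\pi V_S$ is
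$\bigoplus_j\cO_Ss_{\ell_{ij}}f_j$. The image of $N_k$ in $V_S/W_i$ is then
\[
\bigoplus_j\cO_S\,s_{\min(k,\ell_{ij})}f_j .
\]
It is locally free of rank $n-d_i$, and as $k$ varies these images form the
module $\bigoplus_jJ_{\ell_{ij}}$. So the kernels $W_{i,k}=N_k\cap W_i$ form an
$S$-point of $\Gr(M)$. This point is exact, because on $J_l$ one of $x_k$, $y_k$
is invertible. On $S[1/\pi]$ we have $z_k=\mu(s_k)^{-1}z$, so
$(z_{k-1},z_k,t_k)$ lies in the graph. As $S[1/\pi]$ is schematically dense in
$S$, this triple lies in $\widetilde Z$.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{The projective line}
Let $G=\GL_2$ and let $Q$ be a Borel subgroup, so that $X=Z=\bP^1$. In a
coordinate $a$ centred at $V_1$ we have $\cT_1=\cO_X/(a,\pi)$. Hence $Y$ is the
blow-up of one point of the special fibre, which is the local model of the modular
curve with $\Gamma_0(p)$-level. At the node, the elementary divisors are $1$, $a$
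and $\pi$. The corresponding chart has $m=2$, with $t_1=a$ and $t_2=\pi/a$.

\subsection{Lattice chains}
Let $G=\GL_n$. Put $\Lambda_i=V+\pi^{-1}V_i$ for $0\le i\le h$, and
$\Lambda_{h+1}=\pi^{-1}V$. The scheme $\bM'$ of Rapoport and Zink \cite{RZ96}
parametrizes compatible subbundles $F_i\subset\Lambda_i$ of rank $r$ with
$F_{h+1}=\pi^{-1}F_0$. It maps to $X$ by $F=F_0$, and
\[
\cT_i\simeq\operatorname{coker}\bigl(\Lambda_i/F_i\to\Lambda_{h+1}/F_{h+1}\bigr).
\]
Applying $(**)$ to $V_Y/F$, we see that the image of $\Lambda_i$ in
$(V_Y/F)[1/\pi]$ is locally free of rank $n-r$. So $Y$ maps to $\bM'$, and it is
the blow-up of $\bM'$ along $\fb$ by Lemma \ref{lem:map}.

The same holds for $\mathrm{GSp}_{2g}$ and a self-dual flag, since the duality
conditions are closed and $Y$ is flat. On the Siegel modular variety, $\cT_i$
corresponds to the cokernel of the map of Lie algebras induced by an isogeny in
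the universal chain.

\subsection{Cyclic matrix equations}
Let $q\ge1$ and $\nu\ge2$. Let $\mathcal Z_{q,\nu}$ be the scheme of tuples
$(B_i)_{i\in\mathbb Z/\nu}$ of $q\times q$ matrices such that
\[
B_{i+\nu-1}\cdots B_{i+1}B_i=\pi\cdot\mathrm{id}\qquad\text{for all }i.
\]
These are the matrix singularities studied in \cite{Fa97,Fa01}. In the previous
example take $n=\nu q$, $r=n-q$, $h=\nu-1$ and $d_i=iq$, and group a basis of $V$
into $\nu$ blocks adapted to the flag. Consider the open subset of $\bM'$ on
which, for $1\le i\le\nu$, the $i$-th block divided by $\pi$ gives a basis of
$\Lambda_i/F_i$.

These vectors generate the periodic chain $\Lambda_\bullet$ freely. So a point of
the open subset is the same as a collection of transition matrices
$B_i\colon\Lambda_{i-1}/F_{i-1}\to\Lambda_i/F_i$ satisfying the equations above.
The open subset is therefore $\mathcal Z_{q,\nu}$, and
$\cT_i=\operatorname{coker}(B_\nu\cdots B_{i+1})$. Theorem \ref{thm:B} gives the
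following.

\begin{cor}
For all $q$ and $\nu$, the scheme $\mathcal Z_{q,\nu}$ has a projective
$\GL_q^\nu$-equivariant semistable resolution over $\cO$. It is the blow-up along
the ideal \eqref{eq:ideal} formed from the minors of the products
$B_\nu\cdots B_{i+1}$.
\end{cor}

\section{Smoothness}\label{sec:smooth}
In this section we show that $U$ is smooth over $\bA^m$. We begin with a single
step.

\begin{lem}\label{lem:onestep}
The morphism $\widetilde Z\to\bA^1$ is smooth.
\end{lem}
\begin{proof}
This is clear over $t\ne0$. Let $(z,z',0)$ be a geometric point of
$\widetilde Z$. Let $W$ and $W'$ be corresponding members of the flags $z$ and
$z'$, of dimension $d$. By \eqref{eq:xy}, $x$ and $y$ are the projections $p_0$
and $p_1$ onto $V^0$ and $V^1$. Hence
\[
p_0W'\subset W\cap V^0,\qquad p_1W\subset W'\cap V^1 .
\]
On the quotients, $x$ has rank $r-\dim(W\cap V^0)$ and $y$ has rank
$n-r-\dim(W'\cap V^1)$. So exactness says that
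$\dim(W\cap V^0)+\dim(W'\cap V^1)\le d$, and both inclusions are equalities.
Therefore
\[
\lim_{c\to0}\mu(c)W'=p_0W'\oplus(W'\cap V^1)
=(W\cap V^0)\oplus p_1W=\lim_{c\to\infty}\mu(c)W .
\]
Thus $z$ and $z'$ have a common limit point in $Z$.

The scheme $Z$ is covered by the Weyl group translates of the big cell. Each of
them is torus-equivariantly isomorphic to a product of root subgroups. Choose such
a translate $\Omega$ containing the common limit. Since $\Omega$ is open and
$\mu$-stable, it contains $z$ and $z'$.

As $\mu$ is minuscule, $\Omega$ has coordinates $(a_-,a_0,a_+)$ of weights $-1$,
$0$, $1$. In $\Omega\times\Omega\times\bA^1$ the closure of the graph is given by
\[
a_+=t\,a'_+,\qquad a_0=a'_0,\qquad a'_-=t\,a_- .
\]
This is an affine space over $\bA^1$ with coordinates $(a_-,a_0,a'_+)$.
\end{proof}

\begin{thm}\label{thm:smooth}
The morphism $U\to\bA^m$ is smooth. Hence $U_\ell$ is smooth over $\Sigma_m$ for
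every type $\ell$.
\end{thm}
\begin{proof}
The scheme $U$ is the preimage of the diagonals under a morphism
$\widetilde Z^m\to(Z\times Z)^{m-1}$, whose source is smooth over $\bA^m$. Fix a
geometric point $(z_0,\dots,z_m;t_1,\dots,t_m)$ of $U$. Let
$\Theta_k\subset T_{z_{k-1}}Z\oplus T_{z_k}Z$ be the tangent space to the fibre
of $\widetilde Z$ over $t_k$. It suffices to show that the map
\[
\delta\colon\bigoplus_{k=1}^m\Theta_k\to\bigoplus_{k=1}^{m-1}T_{z_k}Z,
\qquad (v_k,v'_k)_k\mapsto(v'_k-v_{k+1})_k,
\]
is surjective. Following the strategy of \cite{FR25}, we dominate its cokernel by
a group which depends only on the ambient bimodule.

Let $\fg=\fg_-\oplus\fg_0\oplus\fg_+$ be the weight decomposition of the Lie
algebra of $G$, and put
\[
\fg(t)=\{(\xi,\xi')\in\fg\oplus\fg:\ \xi_+=t\xi'_+,\ \xi_0=\xi'_0,\
\xi'_-=t\xi_-\}.
\]
These are the pairs which commute with the maps \eqref{eq:xy}. Let $P_\pm$ be the
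parabolic subgroups with Lie algebras $\fg_0\oplus\fg_\pm$. For $m=1$ they act on
the module $N$: the group $P_+$ by $(\mu(t)g\mu(t)^{-1},g)$, and $P_-$ by
$(g,\mu(t)^{-1}g\mu(t))$. These actions preserve the exact locus and the graph,
hence $\widetilde Z$. The two Lie algebras span $\fg(t)$, so the infinitesimal
action maps $\fg(t_k)$ into $\Theta_k$.

Moreover, $\fg\to T_{z_k}Z$ is surjective. So the cokernel of $\delta$ is a
quotient of the cokernel of
\[
\delta_\fg\colon\bigoplus_{k=1}^m\fg(t_k)\to\bigoplus_{k=1}^{m-1}\fg,
\qquad(\xi_k,\xi'_k)_k\mapsto(\xi'_k-\xi_{k+1})_k .
\]
For $G=\GL(V)$ the latter cokernel is $\operatorname{Ext}^1(N,N)$, which vanishes
because $N$ is projective. In general we solve $\xi'_k-\xi_{k+1}=\eta_k$ weight by
weight. In weights $0$ and $1$, the element $\xi'_k$ is arbitrary and determines
$\xi_k$. We put $\xi'_m=0$ and $\xi'_k=\xi_{k+1}+\eta_k$, descending in $k$. In
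weight $-1$, the element $\xi_k$ is arbitrary and determines $\xi'_k$. We put
$\xi_1=0$ and $\xi_{k+1}=\xi'_k-\eta_k$, ascending in $k$. Hence $\delta_\fg$ and
$\delta$ are surjective.
\end{proof}

\section{Semistable resolutions}\label{sec:resolution}
Let $Y'$ be the blow-up of $Z$ along the ideal \eqref{eq:ideal} of the family
$(\cT'_i)$. We first show that the schemes $U_\ell$ are charts for $Y'$.

\begin{prop}\label{prop:charts}
The scheme $Y'$ is semistable.
\end{prop}
\begin{proof}
The generic fibre is $Z_K$. Let $y$ be a point of the special fibre. The family
$(\cT'_i)$ is ordered on $Y'$, and $\cT'_0\simeq(\cO_{Y'}/\pi)^{n-r}$. So the
distinct ideals of $\cO_{Y',y}$ generated by the elementary divisors, together
with the unit ideal, form a chain
\[
(1)=(\sigma_0)\supsetneq(\sigma_1)\supsetneq\dots\supsetneq(\sigma_m)=(\pi),
\qquad\sigma_0=1,\quad\sigma_m=\pi .
\]
The sheaf $\cT'_i$ is generated by $n-d_i$ elements. Hence there are a
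neighbourhood $Y^\circ$ of $y$ and a type $\ell$ such that, on $Y^\circ$, the
ratios $\sigma_k/\sigma_{k-1}$ are regular and
\[
\cT'_i\simeq\bigoplus_j\cO_{Y^\circ}/(\sigma_{\ell_{ij}}).
\]
Each of the values $1,\dots,m$ occurs among the $\ell_{ij}$.

By Theorem \ref{thm:smooth} and $(*)$, the scheme $U_\ell$ is semistable, and in
particular flat. By Proposition \ref{prop:points}, the pull-back of $(\cT'_i)$
along $z_0\colon U_\ell\to Z$ is ordered. So $z_0$ lifts to a morphism
$\rho\colon U_\ell\to Y'$. We claim that
\begin{equation}\label{eq:chart}
\rho^{-1}(Y^\circ)\simeq Y^\circ\times\bG_m^{m-1}.
\end{equation}

Both sides are flat, so it is enough to compare their points with values in a
flat scheme $S$. By Proposition \ref{prop:points} and the universal property of
$Y'$, a point of the left side is a pair consisting of $w\in Y^\circ(S)$ and
$t\in\Sigma_m(S)$ such that, locally,
\[
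\bigoplus_j\cO_S/(w^*\sigma_{\ell_{ij}})\simeq\bigoplus_j\cO_S/(s_{\ell_{ij}})
\qquad\text{for all }i.
\]
The elements on each side are non-zero-divisors, totally ordered by divisibility.
Comparing Fitting ideals, we see that the condition is equivalent to
$(s_k)=(w^*\sigma_k)$ for all $k$. Thus $s_k=u_k\,w^*\sigma_k$ with unique units
$u_k$, and $u_0=u_m=1$. Conversely, any units $u_1,\dots,u_{m-1}$ determine a
unique $t$. This proves \eqref{eq:chart}.

So $Y^\circ\times\bG_m^{m-1}$ is semistable, and by $(*)$ so is $Y^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Consider the morphisms
\[
G\to X,\quad g\mapsto gV^0,\qquad\text{and}\qquad
G\to Z,\quad g\mapsto g^{-1}V_\bullet .
\]
Both are smooth and surjective with geometrically connected fibres. The element
$g$ maps $V^0+g^{-1}V_i+\pi V$ onto $gV^0+V_i+\pi V$. So $\cT_i$ and $\cT'_i$ have
isomorphic pull-backs to $G$. Blowing up commutes with flat base change, and
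therefore
\[
Y\times_XG\simeq Y'\times_ZG .
\]
By Proposition \ref{prop:charts} and $(*)$, the scheme $Y$ is semistable. By
Lemma \ref{lem:map}, it is the blow-up of $\bM$ along $\fb$, and $Y\to\bM$ is
equivariant.
\end{proof}

A \emph{local model diagram} for a scheme $\cS$ consists of a $\cG$-torsor
$\widetilde\cS\to\cS$ and a smooth equivariant morphism $\widetilde\cS\to\bM$.
For integral models of Shimura varieties such diagrams are constructed in
\cite{dJ93,RZ96,KP18}.

\begin{cor}
Suppose that the closure of $\mathbf f$ contains a special vertex and that $\cS$
has a local model diagram. Then $\cS$ becomes semistable after one blow-up with
centre in the special fibre.
\end{cor}
\begin{proof}
The invariant ideal $\fb\cO_{\widetilde\cS}$ descends to $\cS$. The pull-back of
the corresponding blow-up to $\widetilde\cS$ is $\widetilde\cS\times_\bM Y$, which
is smooth over $Y$. The fibres of $\cG$ are connected, so $(*)$ applies.
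\end{proof}

\section{Facets without a special vertex}\label{sec:nonspecial}
We return to the adjoint group $G$ and assume that the closure of $\mathbf f$
contains no special vertex. Let $Y$ now be a model as in Theorem \ref{thm:C}.
After an unramified base change, which preserves the hypotheses and the
multiplicities, we may assume that $\kappa$ is algebraically closed.

We take $\mathbf f$ to be a face of the fundamental alcove of a split maximal
torus $\mathsf T$, and $\mu$ to be dominant. The torus $\mathsf T$ extends to a
split torus in $\cG$. In some simple factor, all the simple affine roots attached
to special nodes vanish on $\mathbf f$. This factor is not of type $A$, and the
roots in question are
\[
\begin{array}{ll}
B_n:&\eps_1-\eps_2,\quad 1-\eps_1-\eps_2;\\[2pt]
C_n:&1-2\eps_1,\quad 2\eps_n;\\[2pt]
D_n:&\eps_1-\eps_2,\quad 1-\eps_1-\eps_2,\quad
\eps_{n-1}-\eps_n,\quad\eps_{n-1}+\eps_n .
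\end{array}
\]
Let $H\supset\mathsf T$ be the Levi subgroup whose roots are those in the rational
span of their gradients. It has type $B_2$, $C_2$ or $D_4$ respectively. The
cocharacter $\mu$ is $\eps_1$ or $\frac12(\eps_1+\dots+\eps_{n-1}\pm\eps_n)$ on
this factor, so it is not central in $H$. Let $C\subset\mathsf T$ be the maximal
central torus of $H$, and let $X_H\subset X_K$ be the $H$-orbit of the point
defined by $\mu$. It is a connected component of the fixed locus $X_K^C$.

\begin{lem}\label{lem:quadric}
There is a homomorphism $\SL_{2,\cO}\to\cG$, with generic fibre in $H$, and an
isomorphism of $X_H$ with the projective quadric
\[
\pi\det a+\det b=0,
\]
such that $\SL_2$ acts by simultaneous conjugation. Here $a$ is a $2\times2$
matrix. The matrix $b$ is an arbitrary $2\times2$ matrix in type $D$, and a scalar
one in types $B$ and $C$.
\end{lem}
\begin{proof}
The facet $\mathbf f$ projects to the unique non-special vertex of the fundamental
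alcove of $H$. Using $C_2\simeq B_2$ and triality for $D_4$, both of which respect
this vertex, we may assume that $X_H$ is the quadric of isotropic lines in the
vector representation. The vertex is then $(\frac12,\frac12)$ or
$(\frac12,\frac12,0,0)$. Let $v_{\pm1},v_{\pm2}$, together with $v_0$ or
$v_{\pm3},v_{\pm4}$, be the standard basis.

Each affine root in the list gives a homomorphism $\SL_{2,K}\to H$. It maps
$\SL_2(\cO)$, which is generated by two root subgroups, into $\cG(\cO)$. So it
extends to $\SL_{2,\cO}\to\cG$ by \cite[1.7.6]{BT84}. These homomorphisms commute,
because the gradients are strongly orthogonal.

The first two copies of $\SL_2$ preserve the lattice spanned by
$v_1,v_2,\pi v_{-1},\pi v_{-2}$. It can be identified with $\Mat_2(\cO)$ so that
they act by left and right multiplication and the quadratic form is $\pi\det$. In
type $B_2$ the remaining vector $v_0$ is fixed and has norm $1$. In type $D_4$ the
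other two copies act in the same way on the lattice spanned by
$v_{\pm3},v_{\pm4}$, where the form is $\det$. We take the diagonal $\SL_2$.
\end{proof}

Let $Y_H$ be the closure of $X_H$ in $Y$. It is proper, flat and stable under
$\SL_{2,\cO}$.

\begin{lem}\label{lem:fixed}
The scheme $Y_H$ is regular. Every component of its special fibre is smooth, and
has the same multiplicity as some component of the special fibre of $Y$.
\end{lem}
\begin{proof}
Let $y\in Y_H$ be a closed point. It is fixed by $C$, so the rings
$\cO_{Y,y}/\mathfrak m_y^j$ are compatibly graded by the characters of $C$. The
components of the special fibre through $y$ are $C$-stable. So they have
homogeneous equations $f_1,\dots,f_m$ in the completed local ring, and we extend
these to a homogeneous regular system of parameters.

The fixed scheme $Y^C$ is cut out at $y$ by the parameters of non-zero degree.
Hence it is regular at $y$. Since $X_H$ is a component of its generic fibre, it
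coincides with $Y_H$ near $y$. Up to a unit, $\pi=f_1^{e_1}\cdots f_m^{e_m}$ with
all $e_k>0$, and $\pi$ is not zero on $Y_H$. So every $f_k$ has degree zero. The
$f_k$ therefore restrict to a part of a regular system of parameters on $Y_H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The point $(a,b)=(\mathrm{id},\sqrt{-\pi}\cdot\mathrm{id})$ of $X_H$ is fixed by
$\SL_2$. As $Y_H$ is proper, it specializes to a point $y$ of the special fibre
which is fixed by $\SL_{2,\kappa}$. Let $D$ be a component of the special fibre of
$Y_H$ through $y$. It is smooth and stable under $\SL_{2,\kappa}$. By Lemma
\ref{lem:fixed} it is enough to show that its multiplicity is even. Suppose that
it is odd.

Let $v$ be the valuation defined by $D$, and let $\varpi$ be a uniformizer for
$v$. Write the coordinates of the generic point of $X_H$ as $a=\varpi^\alpha a_0$
and $b=\varpi^\beta b_0$, where $a_0$ and $b_0$ are integral and have non-zero
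reductions. The equation of the quadric gives
\[
v(\pi)+2\alpha+v(\det a_0)=2\beta+v(\det b_0).
\]
Since $v(\pi)$ is odd, one of the two determinants is not a unit. So $a_0$ or
$b_0$ reduces to a matrix of rank one along $D$.

The rational maps $[a]$ and $[b]$ from $Y_H$ to $\bP(\Mat_2(\cO))$ are equivariant
and defined in codimension one. Taking the image of the rank one matrix, we obtain
an $\SL_2$-equivariant rational map $\varphi\colon D\dashrightarrow\bP^1$, for the
standard action on $\bP^1$.

The map $\varphi$ is defined on an invariant open subset of $D$ whose complement
has codimension at least two. Since $D$ is smooth, $\varphi^*\cO_{\bP^1}(1)$
extends to an $\SL_2$-linearized line bundle $\mathcal L$ on $D$. The central
subgroup scheme $\boldsymbol\mu_2\subset\SL_2$ acts trivially on $X_H$, hence on
$Y_H$ and on $D$. As $D$ is connected, it acts on $\mathcal L$ by a single
character. This character is non-trivial, because it is so on $\cO_{\bP^1}(1)$. On
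the other hand, the fibre $\mathcal L_y$ is a one-dimensional representation of
$\SL_2$, and so it is trivial. This is a contradiction.
\end{proof}

\begin{rem}
The proof applies without change to a model over the ring of integers of a finite
extension of $K$. It produces a component along which $\pi$ vanishes to even
order. Hence, for the facets of this section, an equivariant semistable model can
exist only over an extension of even ramification index.
\end{rem}

\end{document}
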